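# The sharp Sobolev inequality and endpoint integrability for $m$-subharmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2\le m<n$. We prove the Sobolev inequality for the complex $m$-Hessian energy at the critical exponent $n(m+1)/(n-m)$, with the best constant and all extremals. We also prove the endpoint form of Błocki's integrability conjecture: every $m$-subharmonic function is locally in weak $L^{nm/(n-m)}$. Consequences include the volume–capacity inequality with the critical exponent and the optimal Hölder embedding of the Åhag–Czyż metric space into a Lebesgue space.

## 1. Introduction

Let $2\le m<n$. For a Hermitian matrix, let $\sigma_k$ be the $k$-th elementary symmetric function of its eigenvalues, and put $\Gamma_m=\{\sigma_1,\dots,\sigma_m>0\}$. A subharmonic function $u$ on an open subset of $\mathbb C^n$ is *$m$-subharmonic* if the complex Hessians of its mollifications lie in $\overline\Gamma_m$. We normalize the Hessian measure so that $H(u)=\sigma_m(u_{j\bar k})\,dV$ for smooth $u$. The energy is
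$$E(u)=\int(-u)\,H(u).$$

Let $\Omega$ be a bounded $m$-hyperconvex domain. The class $\mathcal E_{0,m}(\Omega)$ consists of the bounded $m$-subharmonic functions with zero boundary values and finite Hessian mass. The class $\mathcal E_{1,m}(\Omega)$ consists of their decreasing limits with bounded energy. Åhag and Czyż [1] proved that $\mathcal E_{1,m}(\Omega)$ is complete for the metric
$$d(u,v)=\tfrac1{m+1}\big(2E(u\wedge v)-E(u)-E(v)\big),$$
where $u\wedge v$ is the largest $m$-subharmonic minorant of $\min(u,v)$. They also showed that $d$-convergence implies $L^1$-convergence.

Two questions underlie this theory: how large a function of given energy can be, and how singular an arbitrary $m$-subharmonic function can be. We answer both in sharp form. Put
$$\kappa=\frac n{n-m},\qquad P=m\kappa,\qquad q=(m+1)\kappa,\qquad \alpha=\frac{2(n-m)}m,\qquad \phi(z)=(1+|z|^2)^{-\alpha/2}.$$
A *bubble* is a function $c\,\phi(\mu(z-z_0))$ with $c,\mu>0$ and $z_0\in\mathbb C^n$.

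### Previous results

*Sobolev inequalities.* Zhou [18] and Åhag–Czyż [2] proved $\|u\|_{L^s}^{m+1}\le C_{s,\Omega}E(u)$ for $s<q$; see also Wang–Zhou [16]. Dinew and Kołodziej [9] proved $|K|\le C\operatorname{cap}_m(K)^\tau$ for $\tau<\kappa$. C. Li [11] identified the critical exponent through a Pohozaev identity and studied the radial problem. To our knowledge, the cases $s=q$ and $\tau=\kappa$ were not known with any constant.

For the real Hessian, the sharp inequality is due to X.-J. Wang [17]. Moving planes and symmetrization, the usual tools for such results, are not available in the complex case. For $m=n$, the sharp Moser–Trudinger inequality was obtained recently; see [8] and the work of Chen and Ma cited there.

*Integrability.* Błocki [4] conjectured that $m$-subharmonic functions lie in $L^s_{\rm loc}$ for all $s<P$. After partial results in [9, 2], this was proved by Pang, Sun, Wang and Zhou [15]. Their estimate is $|\{u<-t\}|\le C_st^{-s}$ for each $s<P$.

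### New results

**Theorem A.** *Let $u\in\mathcal E_{1,m}(\Omega)$, or let $u$ be a bounded $m$-subharmonic function on $\mathbb C^n$ that tends to $0$ at infinity and has finite energy. Then*
$$S\,\|u\|_{L^q}^{m+1}\le E(u),\qquad S=\binom nm\Big(\frac{\pi(n-m)}m\Big)^m\Big(\frac{\Gamma(n/m)}{\Gamma(n+n/m)}\Big)^{m/n}.$$
*On $\mathbb C^n$, equality holds if and only if $u=0$ or $-u$ is a bubble. On every $\Omega$, the constant is optimal and equality holds only for $u=0$.*

**Theorem B.** *There is $C=C(n,m)$ such that every $m$-subharmonic $u\le0$ on the ball $B_4$ satisfies*
$$|\{u<-t\}\cap B_1|\le C\Big(\frac1t\int_{B_4}|u|\Big)^{P}\qquad(t>0).$$

The function $u=-|z|^{-\alpha}$ has $|\{u<-t\}|=ct^{-P}$, so this decay cannot be improved.

**Corollary C.**

1. *For $u,v\in\mathcal E_{1,m}(\Omega)$ we have $S\|u-v\|_{L^q}^{m+1}\le(m+1)\,d(u,v)$, and the constant is optimal.*
2. *For compact $K\subset\Omega$ we have $|K|\le(S^{-1}\operatorname{cap}_m(K,\Omega))^{n/(n-m)}$, with the capacity defined using $H$.*
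3. *If $u<0$ is continuous and $m$-subharmonic on $\mathbb C^n$, $H(u)=(-u)^{q-1}dV$, and $u=O(|z|^{-\alpha})$, then $-u$ is a bubble.*

Both theorems rest on one differential inequality, (3.1) below. Its integrated form shows that maximizers of subcritical problems converge to bubbles. Its pointwise form gives a gradient bound for potentials with many poles, independent of their number and position. This bound is what reaches the endpoint in Theorem B. The proof does not use [15].

Several ideas have antecedents.

- Inequality (3.1) follows Obata's method [14]. Dai, Fu, Gui and Qin [7] developed that method for real Hessian equations, using a quantitative Newton–Maclaurin inequality of the kind proved in Lemma 3.1.
- The use of symmetries in Lemma 2.2 goes back to Bedford and Taylor [3].
- Lemma 5.1 is inspired by the Liouville theorem of Dinew and Kołodziej [10].
- The gradient bound in Lemma 5.2 is analogous to Colding's bound for Green functions [6].

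## 2. Preliminaries

Write $\langle z\rangle=(1+|z|^2)^{1/2}$, $p=q-1$, $\gamma=p/m$ and $d\nu=\phi^q\,dV$. We will use the identities
$$m(\alpha+2)=\alpha P=2n,\qquad \alpha(\kappa-1)=2,\qquad \alpha p=2n+2,\qquad n(\gamma-1)=q.$$

Let $\mathcal S(\Omega)$ be the cone of functions $w\ge0$ such that $-w$ is $m$-subharmonic. Write $\sigma_k[w]=\sigma_k(-w_{j\bar l})$, understood as a measure when $w$ is not smooth. Direct computation gives
$$\sigma_m[\phi]=\binom nm(\alpha/2)^m\phi^p,\qquad \int\phi^q=\frac{\pi^n\,\Gamma(n/m)}{\Gamma(n+n/m)}.$$
Thus bubbles give equality in Theorem A. Also $|z|^{-\alpha}\in\mathcal S(\mathbb C^n)$, and $\sigma_m[|z|^{-\alpha}]=0$ away from $0$.

We use the following standard facts.

**(F1)** [4, 13] The cone $\mathcal S$ is stable under averaging of translates, nonnegative concave increasing functions, and $L^1_{\rm loc}$ limits. Its $L^1_{\rm loc}$-bounded subsets are precompact. For locally bounded $m$-subharmonic functions, $u'H(u)$ is weakly continuous along locally uniform limits and decreasing limits. The comparison principle holds: on a bounded open set, if $w,w'\in\mathcal S$ are bounded, $\sigma_m[w]\le\sigma_m[w']$, and $w\le w'$ at the boundary, then $w\le w'$. For $k\le m$, the Chern–Levine–Nirenberg inequality reads
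$$\int_{B_R}\sigma_k[w]\le CR^{2n-2k}\sup_{B_{2R}\setminus B_R}w^k.$$

**(F2)** [12, 9] On a ball $B$, for positive $g\in C^\infty(\overline B)$, there is $w\in\mathcal S(B)\cap C^\infty(\overline B)$ with $\sigma_m[w]=g^m$ and $w|_{\partial B}=0$. It satisfies $\sup w\le C_{b,B}\|g\|_{L^b}$ for every $b>n$.

**(F3)** [13], [1, Theorem 2.3] Every bounded $f\ge0$ with compact support in $\Omega$ is the density of $H(\varphi)$ for some $\varphi\in\mathcal E_{0,m}(\Omega)$. For $u,\varphi\in\mathcal E_{1,m}(\Omega)$,
$$\int(-u)H(\varphi)\le E(u)^{1/(m+1)}E(\varphi)^{m/(m+1)}.$$

Let $M_rw(x)$ be the mean of $w$ on $B(x,r)$. For $w\in\mathcal S$, it is continuous and nonincreasing in $r$. For $w\in\mathcal S(B(x,3r))$, superharmonicity gives
$$w\ge4^{-n}M_rw(x)\quad\text{on }\overline B(x,r),\tag{2.1}$$
$$\int_{B(x,r)}(w-M_sw)\le C(s/r)^2\int_{B(x,3r)}w\qquad(s\le r).\tag{2.2}$$
For continuous $w\in\mathcal S(B(x,1))$ we also have
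$$r^\alpha M_rw(x)\le C\int_{B(x,1)}w\qquad(r\le1).\tag{2.3}$$
Indeed, for $r\le1/3$, (2.1) and comparison give $w\ge4^{-n}M_rw(x)\,r^\alpha(|z-x|^{-\alpha}-1)$ on $r<|z-x|<1$.

### The solution operator

The function $\sigma_m^{1/m}$ is superadditive on $\Gamma_m$. Hence the solution map $\mathcal G_B:g\mapsto w$ of (F2) is monotone, positively homogeneous and subadditive. By (F2), it is therefore Lipschitz from $L^b$ to $C(\overline B)$. It extends, with the same properties, to bounded measurable $g\ge0$.

Let $\mathcal D$ be the set of measurable $g$ with $0\le g\le C\phi^\gamma$ for some $C$. For $g\in\mathcal D$, comparison gives $\mathcal G_{B_R}g\le C\phi$. It also gives $0\le\mathcal G_{B_{R'}}g-\mathcal G_{B_R}g\le CR^{-\alpha}$ on $B_R$ when $R'>R$. Thus
$$\mathcal Gg=\lim_{R\to\infty}\mathcal G_{B_R}g$$
exists. It is the unique continuous $w\in\mathcal S(\mathbb C^n)$ that tends to $0$ at infinity and satisfies $\sigma_m[w]=g^m$.

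The operator $\mathcal G$ is monotone and sublinear, so $|\mathcal Gg_1-\mathcal Gg_2|\le\mathcal G|g_1-g_2|$. If $\Phi$ is a holomorphic similarity of ratio $\mu$, then $\mathcal G(g\circ\Phi)=\mu^{-2}(\mathcal Gg)\circ\Phi$. If $g\ne0$, comparison with $|z|^{-\alpha}$ gives $\mathcal Gg\ge c\phi$ for some $c>0$.

**Lemma 2.1.** *For $g\in\mathcal D$ and $b>n$,*
$$\mathcal Gg\le C_b\,\|g/\phi^\gamma\|_{L^b(\nu)}\,\phi.\tag{2.4}$$
*If $\omega$ is a probability density and $g*\omega\in\mathcal D$, then $\mathcal G(g*\omega)\le(\mathcal Gg)*\omega$.*

*Proof.* Suppose $g$ is supported in $\overline B_1$, and let $A=\sup\mathcal Gg$. Comparison gives $\mathcal Gg\le A|z|^{-\alpha}$, and then $A\le\sup\mathcal G_{B_2}g+2^{-\alpha}A$. Hence $A\le C\|g\|_{L^b}$. By scaling, if $g$ is supported in $\overline B_R$ with $R\ge1$, then
$$\mathcal Gg\le CR^{2+\alpha-2n/b}\|g\|_{L^b}\,\phi.$$

Split a general $g$ over $B_1$ and the dyadic shells. The piece at radius $R=2^j$ has $L^b$ norm at most $CR^{-\alpha\gamma+\alpha q/b}\|g/\phi^\gamma\|_{L^b(\nu)}$. The total exponent of $R$ is $-\frac2m(1-\frac nb)<0$. Summing over $j$ bounds every $\mathcal G_{B_R}g$ and proves (2.4).

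If $\omega$ has compact support, approximate $g*\omega$ in the norm of (2.4) by convex combinations of translates of $g$, and use sublinearity. The general case follows by truncating $\omega$. ∎

**Lemma 2.2.** *Let $G(z,s)$ be smooth and positive on $\mathbb C^n\times(0,\infty)$. Suppose that on each region $C^{-1}\phi(z)\le s\le C\phi(z)$,*
$$|\nabla_z^i\partial_s^jG|\le C'\langle z\rangle^{-i}\phi^{\gamma-j}\qquad(i+j\le2).$$
*If $w$ is comparable to $\phi$ and $w=\mathcal G(G(\cdot,w))$, then $w$ is smooth and $|\nabla w|\le C\phi/\langle z\rangle$.*

*Proof.* For every $\eta>0$ there are $C_\eta$ and $R$ such that $\|y\|_{L^b(\nu)}\le\eta\|y\|_\infty+C_\eta\|y\|_{L^1(B_R)}$. So if $Y\ge0$ and $Y/\phi$ is bounded, (2.4) gives
$$Y\le C_0\,\mathcal G\big(\phi^\gamma(\varepsilon+Y/\phi)\big)\quad\Longrightarrow\quad Y\le C\phi\,\big(\varepsilon+\|Y\|_{L^1(B_R)}\big),\tag{2.5}$$
with $C$ and $R$ depending only on $C_0$. Put $g=G(\cdot,w)$.

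Let $\Phi_t$ be a one-parameter group of translations, unitary maps or dilations, with ratios $\mu_t$. For small $t$, put $Y=|\mu_t^{-2}w\circ\Phi_t-w|$. Then
$$Y\le\mathcal G|g\circ\Phi_t-g|,\qquad |g\circ\Phi_t-g|\le C\phi^\gamma(|t|+Y/\phi).$$
Superharmonic functions lie in $W^{1,1}_{\rm loc}$, so $\|Y\|_{L^1(B_R)}\le C|t|$. By (2.5), $Y\le C|t|\phi$. Since $U(n)$ is transitive on spheres, this proves the gradient bound.

Next put $Y=w-M_tw\ge0$. Lemma 2.1 gives $Y\le\mathcal G|g-M_tg|$. Taylor's formula and the gradient bound give $|g-M_tg|\le C\phi^\gamma(t^2+Y/\phi)$. By (2.2) and (2.5), $Y\le Ct^2\phi$. Hence $\Delta w$ is bounded, and $w\in W^{2,s}_{\rm loc}$ for all $s<\infty$.

It follows that, locally, the matrix $(-w_{j\bar k})$ lies almost everywhere in a compact subset of $\Gamma_m$. On that set, $\sigma_m^{1/m}$ agrees with the infimum of its tangent linear forms at points of the set. This infimum is a concave, uniformly elliptic function of the real Hessian. Since $g$ is locally Lipschitz, the Evans–Krylov–Caffarelli theorem [5, Theorems 6.6 and 8.1] gives $w\in C^{2,\beta}_{\rm loc}$ for some $\beta>0$. Schauder theory gives smoothness. ∎

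## 3. The differential inequality

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of a matrix in $\Gamma_m$, and put
$$T_j=\frac{\partial\sigma_m}{\partial\lambda_j},\qquad \ell_j=\lambda_jT_j-\frac mn\sigma_m,\qquad D=\sum_jT_j\lambda_j^2-\frac mn\sigma_1\sigma_m.$$
We recall the standard bound $T_j\ge m\sigma_m/(n\sigma_1)>0$.

**Lemma 3.1.** *For every $j$, $D\ge\kappa\,\ell_j^2/T_j$.*

*Proof.* Let $s_k$ be the elementary symmetric functions of the $n-1$ eigenvalues other than $\lambda_j$. Then $s_1,\dots,s_{m-1}>0$, $T_j=s_{m-1}$ and $\sigma_k=\lambda_js_{k-1}+s_k$. Moreover $D=\kappa^{-1}\sigma_1\sigma_m-(m+1)\sigma_{m+1}$. Expanding, we find
$$D-\frac{\kappa\ell_j^2}{T_j}=\frac{\sigma_m}{ns_{m-1}}\Big[(n-m)s_1s_{m-1}-m(n-1)s_m\Big]+\Big[\frac{m(n-m-1)}{n-m}\frac{s_m^2}{s_{m-1}}-(m+1)s_{m+1}\Big].$$
To check this, note that the terms in $\lambda_j^2$ cancel on the left. Then compare the coefficients of $\lambda_j$ and the values at $\lambda_j=-s_m/s_{m-1}$. Both brackets are nonnegative by the Newton–Maclaurin inequalities in $n-1$ variables. ∎

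Now let $w\in\mathcal S$ be smooth and positive, with $f=\sigma_m[w]>0$. Let $T^{j\bar k}$ be the derivative of $\sigma_m$ at $(-w_{j\bar k})$. It is positive definite and divergence free. For real functions put
$$Lh=T^{j\bar k}h_{j\bar k},\qquad T(h,h')=\operatorname{Re}T^{j\bar k}h_jh'_{\bar k},\qquad \partial h\cdot\partial h'=\operatorname{Re}\sum_kh_kh'_{\bar k}.$$
The operator $\mathcal Lh=w^2Lh+2w\,T(w,h)$ is symmetric, because $\int h'\mathcal Lh=-\int w^2T(h,h')$ when one of the two functions has compact support. Define
$$Z=|\partial w|^2,\qquad t=Z/w,\qquad Q=Z\,w^{-\kappa-1}.$$
In unitary coordinates that diagonalize $(-w_{j\bar k})$ at a given point, put
$$X=\sum_{j,k}T_j\,\big|w_{jk}-\kappa w_jw_k/w\big|^2.$$
The function $v=w^{1-\kappa}$ satisfies $v_{jk}=(1-\kappa)w^{-\kappa}(w_{jk}-\kappa w_jw_k/w)$, so $X$ measures its holomorphic Hessian.

**Proposition 3.2.** *We have*
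$$w^{\kappa-1}\mathcal LQ\ge X+\frac mnf\sigma_1[w]-2\,\partial f\cdot\partial w+(p+m+\kappa-1)ft.\tag{3.1}$$
*Suppose in addition that $w$ is defined on $\mathbb C^n$ and is comparable to $\phi$, that $\langle z\rangle|\nabla w|\le C\phi$, and that $f+\langle z\rangle|\nabla f|\le C\phi^p$. Then*
$$\int w^{1-\kappa}X\le\Big(2-\frac mn\Big)\int w^{1-\kappa}\big(\partial f\cdot\partial w-pft\big).\tag{3.2}$$

*Proof.* We have $Lw=-mf$ and $Lw_k=-f_k$. Hence
$$LZ=\sum_{j,k}T_j|w_{jk}|^2+\sum_jT_j\lambda_j^2-2\,\partial f\cdot\partial w,$$
$$T(Z,w)=\operatorname{Re}\sum_{j,k}T_jw_{jk}w_{\bar j}w_{\bar k}-\sum_jT_j\lambda_j|w_j|^2.$$
The product rule gives
$$w^{\kappa-1}\mathcal LQ=LZ-2\kappa\frac{T(Z,w)}w+\kappa(\kappa+1)\frac{Z\,T(w,w)}{w^2}+(\kappa+1)mft.$$
Since $\kappa m/n=\kappa-1$, this equals the right side of (3.1) plus
$$D+2\kappa\sum_j\ell_j\frac{|w_j|^2}w+\kappa t\sum_jT_j\frac{|w_j|^2}w.$$
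This remainder is a convex combination of the numbers $D+2\kappa t\ell_j+\kappa t^2T_j$. By Lemma 3.1, each of them is at least $\kappa(\ell_j+tT_j)^2/T_j\ge0$. This proves (3.1).

Multiply (3.1) by $\chi w^{1-\kappa}$, where $\chi$ is a standard cutoff between $B_R$ and $B_{2R}$, and integrate. The hypotheses imply that $Q$ is bounded and that $|\mathcal L\chi|\le CR^{-2\alpha-2}\sigma_{m-1}[w]$. By (F1), $\int_{B_{2R}}\sigma_{m-1}[w]\le CR^{\alpha+2}$. Therefore
$$\int\chi\,\mathcal LQ=\int Q\,\mathcal L\chi=O(R^{-\alpha}).$$
Another integration by parts gives
$$\int\chi w^{1-\kappa}f\sigma_1[w]=\int\chi w^{1-\kappa}\big(\partial f\cdot\partial w-(\kappa-1)ft\big)+O(R^{-\alpha-2}).$$
Finally, $p+m+(1-\frac mn)(\kappa-1)=(2-\frac mn)p$. Letting $R\to\infty$ proves (3.2). ∎

**Lemma 3.3.** *Let $w\in\mathcal S(\mathbb C^n)\cap L^q$ be nonzero. If $v=w^{1-\kappa}$ satisfies $v_{jk}=0$ in distributions for all $j,k$, then $w$ is a bubble.*

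*Proof.* Since $v$ is real, also $v_{\bar j\bar k}=0$, so all third derivatives of $v$ vanish. Thus $v\ge0$ is a Hermitian form plus an affine function. The function $w^q=v^{-n-n/m}$ is integrable, so the form is positive definite and $\min v>0$. After a translation and a unitary map, $v=c+\sum A_j|z_j|^2$ with $c,A_j>0$.

The matrix $(-w_{j\bar k})$ is a positive multiple of $(A_j\delta_{jk}-\frac nmA_jA_k\bar z_jz_k/v)$. Letting $z\to\infty$ along the $j$-th axis gives
$$\sigma_m(A)-\tfrac nmA_j\,\sigma_{m-1}(A|j)\ge0,$$
where $A|j$ means that $A_j$ is omitted. These $n$ numbers sum to zero, so they all vanish. Subtracting two of them gives $(A_j-A_k)\sigma_{m-1}(A|jk)=0$. Since $m-1\le n-2$, the second factor is positive. Hence all $A_j$ are equal. ∎

*Proof of Corollary C(3).* The function $w=-u$ satisfies $w=\mathcal G(w^\gamma)$, so Lemma 2.2 applies. The right side of (3.2) vanishes, so $X=0$. Apply Lemma 3.3. ∎

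## 4. The sharp Sobolev inequality

### 4.1. A dual description of the energy ball

For measurable $f$ with $0\le f\le C\phi^p$, put $Vf=\mathcal G(f^{1/m})$ and $I(f)=\int f\,Vf$. Let $\mathcal B$ be the set of measurable $w\ge0$ on $\mathbb C^n$ such that
$$\int wf\le I(f)^{m/(m+1)}\qquad\text{for all such }f.$$
The set $\mathcal B$ is closed under almost everywhere limits and under passing to smaller nonnegative functions. It is invariant under the dilations $w\mapsto\mu^{2n/q}w(\mu\,\cdot)$.

**Lemma 4.1.** *If $u$ is as in Theorem A and $E(u)\le1$, then $-u\in\mathcal B$. Here functions on $\Omega$ are extended by zero.*

*Proof.* Let $u\in\mathcal E_{1,m}(\Omega)$. By monotone convergence, we may assume that $f$ has compact support in $\Omega$. Solve $H(\varphi)=f\,dV$ by (F3). Comparison gives $-\varphi\le Vf$, so $E(\varphi)\le I(f)$. Now apply the inequality in (F3).

If $u$ is continuous on $\mathbb C^n$, apply this to $u+\varepsilon$ on each component of $\{u<-\varepsilon\}$. Summing with Hölder's inequality gives
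$$\int(-u-\varepsilon)_+f\le\Big(\int(-u-\varepsilon)_+H(u)\Big)^{1/(m+1)}I(f)^{m/(m+1)}.$$
Since $(-u-\varepsilon)_+=\max(u,-\varepsilon)-u$, this extends to bounded $u$ by mollification and (F1). Let $\varepsilon\to0$. ∎

For the inequality and the equality cases in Theorem A, it now suffices to show that
$$\Lambda:=\sup_{w\in\mathcal B}\int w^q$$
equals $S^{-\kappa}$ and is attained only by bubbles. Bubbles of energy $1$ give $\Lambda\ge S^{-\kappa}$.

We first record a subcritical bound. Let $w\in\mathcal B$, $y=w/\phi$ and $A=\{y>t\}$. Testing with $f=\phi^p1_A$ and using (2.4) gives $t\nu(A)\le C\nu(A)^{(1+1/b)m/(m+1)}$. Hence $\nu(A)\le Ct^{-b(m+1)/(b-m)}$. Taking $b$ close to $n$, we obtain
$$\sup_{w\in\mathcal B}\|w/\phi\|_{L^s(\nu)}<\infty\qquad(s<q).\tag{4.1}$$

### 4.2. Subcritical maximizers

Call $\psi$ a *weight* if it is smooth and positive, $\psi\le C\phi$, and $|\nabla^i\psi|\le C\langle z\rangle^{-i}\psi$ for $i=1,2$. For $0<\tau\le1$ and $0\le\eta\le1$, put
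$$J_\tau(w)=\int\psi^\tau w^{q-\tau},\qquad J=J_\tau+\eta J_1.$$
Thus $J(w)=\int F(z,w)$ with $F(z,s)=\psi^\tau s^{q-\tau}+\eta\psi s^{q-1}$. Write $F'=\partial_sF$. By (4.1) and uniform integrability, each $J_\tau$ is bounded on $\mathcal B$ and continuous along almost everywhere convergent sequences in $\mathcal B$.

**Lemma 4.2.** *The functional $J$ has a maximizer $w$ on $\mathcal B$ which lies in $\mathcal S(\mathbb C^n)$, is smooth, solves $\sigma_m[w]=\lambda F'(z,w)$ for some $\lambda>0$, and satisfies the hypotheses of (3.2).*

*Proof.* Let $c_0>0$ be the value of $J$ at the multiple of $\phi$ with energy $1$. For large $N$, put
$$\mathcal B_N=\{w\in\mathcal B:\ w\le N\phi,\ J(w)\ge c_0\}.$$
For $w\in\mathcal B_N$, set $f=F'(\cdot,w)$ and $\hat w=Vf/I(f)^{1/(m+1)}$. Lemma 4.1 gives $\hat w\in\mathcal B\cap\mathcal S$. Moreover
$$\int f\hat w=I(f)^{m/(m+1)}\ge\int fw\ge c_0.$$
Since $F$ is strictly convex in $s$, it follows that $J(\hat w)\ge J(w)$, with equality only if $\hat w=w$.

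Because $n(\gamma-1)=q$, we can choose $b>n$ and $0<\theta<1$ with $b(\gamma-\tau/m-\theta)<q$. We have $f^{1/m}\le C\phi^\gamma(1+w/\phi)^{\gamma-\tau/m}$. So (2.4) and (4.1) give
$$\sup(\hat w/\phi)\le C\big(1+\sup(w/\phi)\big)^\theta,\tag{4.2}$$
with $C$ independent of $N$.

For large $N$, the map $w\mapsto\hat w$ therefore sends $\mathcal B_N$ into $\mathcal B_N\cap\mathcal S$. By compactness in $\mathcal S$, $J$ has a maximizer on $\mathcal B_N$, and this maximizer satisfies $\hat w=w$. By (4.2), it lies in $\mathcal B_{N_0}$ for some $N_0$ independent of $N$. Thus $\max_{\mathcal B_N}J$ is constant for large $N$. Truncating elements of $\mathcal B$ at $N\phi$ shows that this constant is $\sup_{\mathcal B}J$.

Finally, apply Lemma 2.2 with $G=(\lambda F')^{1/m}$ and $\lambda=I(f)^{-m/(m+1)}$. ∎

From now on, "maximizer" means one given by Lemma 4.2.

**Lemma 4.3.** *With $C$ depending only on $n,m,\psi$, every maximizer satisfies*
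$$\int w^{1-\kappa}X\le C\lambda(\tau+\eta).\tag{4.3}$$
*If $\eta=0$, it also satisfies*
$$\int\psi^\tau w^{P+1-\tau}|\nabla\log w|^2\le C.\tag{4.4}$$

*Proof.* Write $F'(z,w)=f_1+f_2$, where $f_i=\eta_i(q-\tau_i)\psi^{\tau_i}w^{p-\tau_i}$, $(\eta_1,\tau_1)=(1,\tau)$ and $(\eta_2,\tau_2)=(\eta,1)$. Then
$$\begin{aligned}\partial f_i\cdot\partial w-pf_it&=\tau_if_iw\big(\partial\log\psi\cdot\partial\log w-|\partial\log w|^2\big)\\&\le\tfrac12\tau_if_iw\big(|\partial\log\psi|^2-|\partial\log w|^2\big).\end{aligned}$$
Since $|\partial\log\psi|^2\le C\phi^{\kappa-1}$, we have
$$\int w^{2-\kappa}f_i\,|\partial\log\psi|^2\le C\eta_i\int(w/\phi)^{P+1-\tau_i}\,d\nu\le C\eta_i.$$
The last step uses (4.1) and $P+1<q$. Inserting these estimates in (3.2) gives
$$\int w^{1-\kappa}X+c\lambda\tau\int\psi^\tau w^{P+1-\tau}|\nabla\log w|^2\le C\lambda(\tau+\eta).$$
Both claims follow. ∎

**Lemma 4.4.** *Fix $\psi$. Suppose that maximizers with $\tau+\eta\to0$ converge in $L^1_{\rm loc}$ to a nonzero $w_*\in L^q$. Then $w_*$ is a bubble, and $\int w_*^q\le S^{-\kappa}$.*

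*Proof.* Fix a ball $B$. By (2.1), the maximizers eventually satisfy $w\ge c>0$ on $B$. Hence $v=w^{1-\kappa}$ converges to $w_*^{1-\kappa}$ in $L^1(B)$.

On $B$ we have $\sigma_m[w]\ge c\lambda$, and so $T_j\ge c\lambda/\sigma_1[w]$. This gives
$$|v_{jk}|^2\le C\sigma_1[w]\,\lambda^{-1}w^{1-\kappa}X.$$
The integrals $\int_B\sigma_1[w]$ are bounded. By Cauchy–Schwarz and (4.3),
$$\int_B|v_{jk}|\le C(\tau+\eta)^{1/2}\to0.$$
By Lemma 3.3, $w_*$ is a bubble.

Since $w_*\in\mathcal B$, testing with $f=\sigma_m[w_*]$ gives $E(-w_*)\le1$. Bubbles give equality in Theorem A, so $\int w_*^q\le S^{-\kappa}$. ∎

### 4.3. Proof of Theorem A

*The constant.* Take $\eta=0$ and $\psi=\phi^k$ with $k>2$. Let $w^{(\tau)}$ be a maximizer, and put $\rho_\tau=\psi^\tau(w^{(\tau)})^{q-\tau}$. By dilation invariance of $\mathcal B$, the function
$$\mu\longmapsto\mu^{-2n\tau/q}\int\psi(z/\mu)^\tau\,(w^{(\tau)})^{q-\tau}$$
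has its maximum at $\mu=1$. Differentiating gives
$$\int\frac{|z|^2}{1+|z|^2}\,\rho_\tau=\frac m{k(m+1)}\int\rho_\tau.$$
Consequently
$$\int_{B_1}\rho_\tau\ge(1-2/k)\,J_\tau(w')\qquad\text{for every }w'\in\mathcal B.\tag{4.5}$$

By (4.1) and (4.4), the functions $(w^{(\tau)})^{(P+1-\tau)/2}$ are bounded in $W^{1,2}(B_1)$. Note that
$$(P+1)\frac n{n-1}=q+\frac\kappa{n-1}>q.$$
The ordinary Sobolev embedding in $\mathbb R^{2n}$ therefore bounds $w^{(\tau)}$ in $L^{q+\varepsilon}(B_1)$, for some $\varepsilon>0$ and all small $\tau$.

Along a sequence $\tau\to0$, we have $w^{(\tau)}\to w_*\in\mathcal B$ in $L^1_{\rm loc}$ and almost everywhere. Use uniform integrability on the left of (4.5) and Fatou's lemma on the right. This gives
$$(1-2/k)\Lambda\le\int_{B_1}w_*^q<\infty.$$
Thus $\Lambda<\infty$, and $w_*$ is a nonzero element of $L^q$. Lemma 4.4 now gives $(1-2/k)\Lambda\le S^{-\kappa}$. Letting $k\to\infty$ proves $\Lambda=S^{-\kappa}$.

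*The extremals.* Let $w_0\in\mathcal B$ satisfy $\int w_0^q=\Lambda$, and let $\varepsilon>0$. Choose a weight $\psi$ with $\int\psi^q=\Lambda$ and $\|\psi-w_0\|_q\le\varepsilon$. For instance, take a nonnegative test function plus a small multiple of $\phi$.

By Hölder's inequality, $J_\tau\le\Lambda$ on $\mathcal B$. Also $J_\tau(w_0)\to\Lambda$ as $\tau\to0$. For each $\eta>0$, choose $\tau\le\eta$ with $J_\tau(w_0)\ge\Lambda-\eta^2$. A maximizer $w$ of $J_\tau+\eta J_1$ then satisfies $J_1(w)\ge J_1(w_0)-\eta$.

Let $\eta\to0$. A subsequence of these maximizers converges to some $w_*\in\mathcal B$ with $J_1(w_*)\ge J_1(w_0)>0$. By Lemma 4.4, $w_*$ is a bubble. Moreover
$$\|w_*\|_q\le\|w_0\|_q,\qquad \int w_0w_*^{q-1}\ge\Lambda-C\varepsilon.$$
By uniform convexity of $L^q$, these bubbles converge to $w_0$ as $\varepsilon\to0$. Their centers and scales stay in a compact set, since otherwise a subsequence would converge weakly to zero. Hence $w_0$ is a bubble.

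*Bounded domains.* Bubbles are positive everywhere, so the inequality is strict for nonzero $u\in\mathcal E_{1,m}(\Omega)$.

For optimality, take a ball $B\Subset\Omega$ and bubbles $w_\mu$ of energy $1$ concentrating at its center. Solve $H(u_\mu)=1_B\sigma_m[w_\mu]\,dV$ in $\mathcal E_{0,m}(\Omega)$. Comparison gives
$$(w_\mu-w_\mu|_{\partial B})_+\le-u_\mu\le w_\mu.$$
Thus $E(u_\mu)\le1$ and $\int|u_\mu|^q\to S^{-\kappa}$. ∎

### 4.4. Proof of Corollary C(1) and C(2)

First let $u\le v$. Take $f\ne0$ and $\varphi$ as in (F3), and put $u_s=\max(u,v+s\varphi)$ for $s\ge0$. For $s<s'$, [1, Propositions 3.3(2) and 2.6] give
$$d(u_s,u_{s'})\ge\int(u_s-u_{s'})H(u_s)\ge(s'-s)\,s^m\int_{\{u<v+s'\varphi\}}(-\varphi)f.$$
The metric $d$ is additive along monotone chains. Summing over partitions of $[0,\infty)$ and refining them, we obtain
$$(m+1)\,d(u,v)\ge\int\frac{(v-u)^{m+1}}{(-\varphi)^m}\,f.$$
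Hölder's inequality and $E(\varphi)\le I(f)$ now give
$$\int(v-u)f\le\big((m+1)d(u,v)\big)^{1/(m+1)}I(f)^{m/(m+1)}.$$
Since $\Lambda=S^{-\kappa}$, this proves (1) when $u\le v$.

In general, $|u-v|\le\max(u-u\wedge v,\ v-u\wedge v)$. As $q>m+1$, it follows that
$$\|u-v\|_q^{m+1}\le\|u-u\wedge v\|_q^{m+1}+\|v-u\wedge v\|_q^{m+1}.$$
Now use $d(u,v)=d(u,u\wedge v)+d(v,u\wedge v)$. Taking $v=0$ shows optimality.

For (2), apply Theorem A to the relative extremal function of $K$. It equals $-1$ almost everywhere on $K$, and its energy is at most $\operatorname{cap}_m(K,\Omega)$. ∎

## 5. Endpoint integrability

Write $A\succeq A'$ if $A-A'\in\overline\Gamma_m$. Put $\theta_h(s)=hs/(h+s)$. This function is concave and increasing, and $\theta_h(s)\le\min(s,h)$.

### 5.1. Decay of means forces strict positivity

**Lemma 5.1.** *For every $K>1$ there are $R>K$ and $c_K>0$ with the following property. Let $w\in\mathcal S(B(x,3Rr))$ be smooth, let $\ell=M_rw(x)>0$, and suppose $M_{Kr}w(x)\le\ell/2$. If $h\ge\ell$ and $Rr\le s\le2Rr$, then $\Psi=M_s\theta_h(w)$ satisfies*
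$$(-\Psi_{j\bar k})\succeq c_K\,\ell^2h^{-1}r^{-2}\,\mathrm{Id}\qquad\text{on }B(x,r).$$

*Proof.* By scaling, assume $x=0$ and $r=\ell=1$, so that $h\ge1$. Put $\zeta=(1+w)^{-1/2}$. Since $-\theta_h''(w)\ge2h^{-1}(1+w)^{-3}$, on $B_1$ we have
$$(-\Psi_{j\bar k})\succeq cR^{-2n}h^{-1}A,\qquad A_{j\bar k}=\int_{B_{R-1}}\zeta_j\zeta_{\bar k}.$$
An orthogonal projection of rank $m$ lies in the open cone $\Gamma_m$. It therefore suffices to find $R$ for which the $m$ largest eigenvalues of $A$ have a uniform positive lower bound.

Suppose there is no such $R$. After unitary changes of coordinates, we obtain $w^i\in\mathcal S(B_{3i})$ satisfying the hypotheses, with
$$\int_{B_{i-1}}|\partial\zeta^i/\partial z_j|^2\le1/i\qquad(j=m,\dots,n).$$
Since $M_\rho w^i(0)\le1$ for $\rho\ge1$, a subsequence converges in $L^1_{\rm loc}$ to some $w\in\mathcal S(\mathbb C^n)$. The limit depends only on $z_1,\dots,z_{m-1}$. It satisfies $M_1w(0)=1$ and $M_Kw(0)\le1/2$.

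An $m$-subharmonic function of $m-1$ variables is plurisubharmonic. Thus $-w$ is an entire plurisubharmonic function that is bounded above. It is therefore constant, a contradiction. ∎

### 5.2. Potentials of many balls

The constants in the next lemma do not depend on the radius or the positions of the balls.

**Lemma 5.2.** *Let $B(x_i,r)$, $1\le i\le N$, be disjoint balls in $B_1$. Put*
$$g_0=r^{-\alpha-2}\sum_i1_{B(x_i,r)},\qquad U=\mathcal Gg_0,\qquad A=M_1U(0).$$
*For every $\varepsilon>0$,*
$$U(z)\le C_\varepsilon N^\varepsilon A\,|z|^{-\alpha}\quad(|z|\ge3),\qquad A\ge c_\varepsilon N^{1/m-\varepsilon}.$$

*Proof.* Put $e(z)=r+\min_i|z-x_i|$. By scaling, the potential of a single ball is comparable to $(r+|z-x_i|)^{-\alpha}$. Monotonicity and subadditivity of $\mathcal G$ give
$$c\,e^{-\alpha}\le U\le CN\,e^{-\alpha}.\tag{5.1}$$

*Step 1: a gradient bound.* Let $\omega$ be the probability density proportional to $(r^2+|z|^2)^{-n-1}$. Put $g=g_0*\omega$ and $W=\mathcal Gg$. Then $g\ge cg_0$ and $|\nabla\log g|\le C/e$. Lemma 2.1 and superharmonicity give
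$$cU\le W\le U*\omega\le U.$$
By Lemma 2.2, $W$ is smooth and $Q=|\partial W|^2W^{-\kappa-1}$ is bounded. We claim that $Q\le C(n,m)$.

Use the notation of Section 3 for $W$, with $f=g^m$. For $0<\beta<1$, the function $QW^\beta$ attains a positive maximum. At that point, $\nabla\log Q=-\beta\nabla\log W$ and $L(\log Q+\beta\log W)\le0$. Hence
$$\mathcal LQ\le\beta mfWQ+(\beta^2-\beta)\,Q\,T(W,W)\le mfWQ.$$
Equivalently, $W^{\kappa-1}\mathcal LQ\le mft$. Comparing with (3.1) gives $ft\le2\,\partial f\cdot\partial W$. At the maximum point, therefore,
$$|\partial\log W|\le2|\partial\log f|\le C/e\le CW^{1/\alpha},$$
where the last step uses (5.1). This says that $Q\le C$ at that point. So $Q\le C(\sup W/W)^\beta$ everywhere, and letting $\beta\to0$ proves the claim.

The claim means that $W^{-1/\alpha}$ has Lipschitz constant at most $C(n,m)$. Put $\delta=N^{-1/\alpha}$. By (5.1), $W^{-1/\alpha}\ge c\delta$ on $\{|x|\ge2\}$. Hence
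$$M_\delta W(x)\ge cW(x)\qquad(|x|\ge2).\tag{5.2}$$

*Step 2: a Harnack inequality with small loss.* Put $w=W/A$ and $\tilde w=U/A$. Then $c\tilde w\le w\le\tilde w$ and $\int_{B_5}w\le C$.

Fix $x_0$ with $|x_0|=3$. Let $x_*$ maximize $(1-|x-x_0|)^\alpha\tilde w(x)$ on $\overline B(x_0,1)$. Put $h=\tilde w(x_*)$ and $\rho=(1-|x_*-x_0|)/2$. Then
$$\tilde w(x_0)\le(2\rho)^\alpha h,\qquad \tilde w\le2^\alpha h\ \text{ on }\overline B(x_*,\rho).$$

Fix $K>1$, with $R$ as in Lemma 5.1. Put $r_j=\delta K^j$, and let $J\ge1$ be the least integer with $r_J\ge1$. We show that
$$\tilde w(x_0)\le C_K\,2^{CJ},\qquad C=C(n,m).\tag{5.3}$$

Let $\Sigma=\{x\in\overline B(x_*,\rho):\tilde w(x)\ge h/2\}$. For $x\in\Sigma$ we have $M_{r_0}w(x)\ge ch$ by (5.2), while $M_{r_J}w(x)\le C$. Consider the condition
$$M_{r_{j+1}}w(x)\le\tfrac12M_{r_j}w(x).\tag{5.4}$$
If some $x\in\Sigma$ satisfies it for no $j<J$, then $h\le C2^J$, and (5.3) follows.

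Otherwise, for each $x\in\Sigma$ take the first $j<J$ satisfying (5.4), and put $\ell=M_{r_j}w(x)$. Then $c2^{-J}h\le\ell\le2^\alpha h$. By (2.3), $r_j^{-2}\ge c\ell^{2/\alpha}$. Define
$$\Psi=\frac1{2^{\alpha+1}J}\sum_{j=0}^{J-1}M_{Rr_j}\theta_{2^\alpha h}(w).$$
This is a smooth element of $\mathcal S(\mathbb C^n)$ with $\Psi\le h/2$. By Lemma 5.1,
$$(-\Psi_{j\bar k})\succeq\mu\,\mathrm{Id}\ \text{ on }\Sigma,\qquad \mu=c_K\,J^{-1}h^{-1}(2^{-J}h)^{2+2/\alpha}.$$

Put $\mu_0=2^\alpha h/\rho^2$. The function $\tilde w-\Psi-\mu_0|x-x_*|^2$ is at least $h/2$ at $x_*$, and it is nonpositive on $\partial B(x_*,\rho)$. It therefore has an interior maximum at a point of $\Sigma$.

If $\mu>\mu_0$, then $-\Psi-\mu_0|x-x_*|^2$ has Hessian in $\Gamma_m$ near that point. Up to a constant, it touches $-\tilde w$ from below there. Subtracting a small quadratic makes the touching strict. This contradicts the comparison principle, because $\sigma_m[\tilde w]=0$ outside $\overline B_1$.

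Thus $\mu\le\mu_0$, that is, $h^{2/\alpha}\rho^2\le C_KJ\,2^{J(2+2/\alpha)}$. This proves (5.3).

*Step 3.* We have $J\le1+\log N/(\alpha\log K)$. For large $K$, (5.3) therefore gives $U\le C_\varepsilon N^\varepsilon A$ on $\partial B_3$. Comparison with $|z|^{-\alpha}$ proves the first assertion. The total mass of $\sigma_m[U]$ is $\int g_0^m=cN$. So the Chern–Levine–Nirenberg inequality gives $N\le C_\varepsilon(N^\varepsilon A)^m$, which is the second assertion. ∎

**Lemma 5.3.** *Let $\Psi\in\mathcal S(B_3)$ be smooth. Suppose $\sigma_m[\Psi]^{1/m}\ge r^{-\alpha-2}$ on $N$ disjoint balls of radius $r\le1$ with centers in $B_2$. Then for every $P'>m$,*
$$N\le C_{P'}\Big(\int_{B_3}\Psi\Big)^{P'}.$$

*Proof.* Fix a small $\varepsilon>0$. First consider the situation of Lemma 5.2. Let $\Psi'\in\mathcal S$ be smooth near $\overline B_\rho$, with $\sigma_m[\Psi']\ge g_0^m$. There is $C_\varepsilon\ge3$ such that $\rho\ge C_\varepsilon N^\varepsilon$ implies $U\le A/2$ on $\partial B_\rho$. Comparison then gives $U\le\Psi'+A/2$, so
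$$M_1\Psi'(0)\ge A/2\ge c_\varepsilon N^{1/m-\varepsilon}.\tag{5.5}$$

Now return to $\Psi$, and put $s=(C_\varepsilon N^\varepsilon)^{-1}$.

If $r>s/2$, then $N\le Cr^{-2n}\le C_\varepsilon' N^{2n\varepsilon}$, so $N$ is bounded. On one of the balls, comparison with a quadratic gives $r^\alpha M_r\Psi\ge c$ at its center. By (2.3), $\int_{B_3}\Psi\ge c$, which suffices.

If $r\le s/2$, some ball $B(y,s/2)$ with $y\in B_2$ contains $N'\ge cs^{2n}N$ of the centers. Apply (5.5) to these $N'$ balls after rescaling, with $\Psi'(z)=s^\alpha\Psi(y+sz)$ and $\rho=1/s$. Together with (2.3), this gives
$$C\int_{B_3}\Psi\ge s^\alpha M_s\Psi(y)\ge c_\varepsilon N^{(1-2n\varepsilon)(1/m-\varepsilon)}.$$
Choose $\varepsilon$ so that the last exponent is at least $1/P'$. ∎

### 5.3. Proof of Theorem B

By mollification, a slight dilation and homogeneity, we may assume that $w=-u$ is smooth and $\int_{B_4}w\le1$. Put
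$$a(t,\rho)=|\{w>t\}\cap B_\rho|.$$
Fix $P'\in(m,P)$. We will choose $K$ large, and then $t_0$ large depending on $K$. Let $t\ge t_0$ and $\rho\le2$.

For each $x\in B_\rho$ with $w(x)>4t$, choose radii $0<r'(x)<r(x)$ such that
$$M_{r'(x)}w(x)=2t,\qquad M_{r(x)}w(x)=t.$$
By (2.3), these radii exist and $r(x)\le C_0t^{-1/\alpha}$. For large $t_0$, all balls used below lie in $B_4$. We split the points into two classes and estimate their outer measures.

*Points with $r(x)\le Kr'(x)$.* Group these points according to the dyadic number $\delta$ with $\delta\le r'(x)<2\delta$. Note that $t\delta^\alpha\le C$. For a fixed $\delta$, put
$$\Psi=M_{2R\delta}\,\theta_{2t}(w)\in\mathcal S(B_3).$$
Then $\Psi\le w$. For each $x$ in the group, Lemma 5.1 gives $\sigma_m[\Psi]^{1/m}\ge c_Kt\delta^{-2}$ on $B(x,\delta)$.

By Lemma 5.3, a maximal disjoint family of these balls has at most $C_K(t\delta^\alpha)^{-P'}$ members. The doubled balls cover the group. Since $\alpha P=2n$, the group has measure at most
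$$C_K\,\delta^{2n}(t\delta^\alpha)^{-P'}=C_K\,t^{-P}(t\delta^\alpha)^{P-P'}.$$
Summing over $\delta$ bounds the measure of the first class by $C_Kt^{-P}$.

*Points with $r(x)>Kr'(x)$.* Vitali's lemma gives disjoint balls $B(x_i,r_i)$, with $r_i=r(x_i)$, such that each point $x$ of this class satisfies $|x-x_i|\le3r_i$ and $r(x)\le2r_i$ for some $i$. For that $i$ we have $2r_i/K>r'(x)$, so
$$w(x)-M_{2r_i/K}w(x)\ge2t.$$
By (2.2), and since $M_{9r_i}w(x_i)\le t$, the second class has measure at most $CK^{-2}\sum_i|B(x_i,r_i)|$. By (2.1), $w\ge4^{-n}t$ on each of these disjoint balls.

Combining the two classes gives
$$a(4t,\rho)\le C_1K^{-2}\,a\big(4^{-n-1}t,\ \rho+C_0t^{-1/\alpha}\big)+C_Kt^{-P},\tag{5.6}$$
where $C_0$ and $C_1$ do not depend on $K$.

Put $b=4^{n+2}$, and choose $K$ so that $C_1K^{-2}b^P\le1/2$. Set
$$s_k=4b^kt_0,\qquad \rho_k=1+C_0\sum_{j>k}(b^jt_0)^{-1/\alpha}.$$
For large $t_0$, we have $\rho_k\le2$ for all $k\ge0$. By (5.6), the numbers $a_k=s_k^P\,a(s_k,\rho_k)$ satisfy $a_k\le\frac12a_{k-1}+C$. Since $a_0\le(4t_0)^P|B_2|$, they are bounded in terms of $n$ and $m$.

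Monotonicity in $t$ now gives $a(t,1)\le Ct^{-P}$ for $t\ge4t_0$. For smaller $t$, the bound follows from $a(t,1)\le|B_1|$. ∎
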